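\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{H\hspace{-3pt}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\fro}[1]{\|#1\|_{\mathsf F}}
\newcommand{\dbl}{\mathsf d_{\mathrm{BL}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}

\title{On the normal approximation of pseudo-likelihood estimators and quasi-posterior distributions in spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
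\maketitle

\begin{abstract}
We consider inference on the inverse temperature and the external field of an Ising model from one configuration of $N$ spins, when the interaction matrix has bounded spectral norm but possibly large absolute row sums. This class contains the Sherrington--Kirkpatrick (SK) and Hopfield models. The maximum pseudo-likelihood estimator of the inverse temperature has been known to be $\sqrt N$-consistent in this setting since Chatterjee (2007), but its limit law has remained open. We show that, at every temperature where the estimator's identifiability condition holds, it is asymptotically a mixture of centered normal laws whose covariance matrix can be computed from the data. We also prove a Bernstein--von Mises theorem for the quasi-posterior distribution built on the pseudo-likelihood. For models with few triangles, the studentized estimator of the inverse temperature is within $O(N^{-1/2})$ of the standard normal law. For the SK model this holds for both parameters jointly, at every $\beta>0$ and every field. This gives confidence and credible sets with asymptotically exact coverage throughout the spin glass phase.
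\end{abstract}

\section{Introduction}\label{sec:intro}

Let $J$ be a known symmetric $N\times N$ matrix with zero diagonal, and let $\sigma\in\{-1,1\}^N$ be a single draw from the Ising model
\begin{equation}\label{model}
\PP_\theta(\sigma)=\frac1{Z_\theta}\exp\Big(\frac\beta2\ip{\sigma}{J\sigma}+h\sum_{k=1}^N\sigma_k\Big).
\end{equation}
We treat two problems together. In the first ($d=1$), $h=0$ and the parameter is $\theta=\beta$. In the second ($d=2$), $\theta=(\beta,h)'$. Set $g=J\sigma$, and let $x_k=g_k$ if $d=1$, and $x_k=(g_k,1)'$ if $d=2$. The constant $Z_\theta$ is intractable, but each spin follows a logistic model given the others. The product of these conditional probabilities is the pseudo-likelihood of \cite{besag},
\[
q_\theta(\sigma)=\prod_{k=1}^N\frac{\exp(\sigma_k\theta'x_k)}{2\cosh(\theta'x_k)}.
\]
Its maximizer $\hat\theta$ is the maximum pseudo-likelihood estimator (MPLE). Together with a prior density $\pi$ on $\R^d$, it defines the quasi-posterior distribution
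\begin{equation}\label{qp}
\check\Pi_N(\mathrm d\theta\,|\,\sigma)\propto q_\theta(\sigma)\pi(\theta)\,\mathrm d\theta .
\end{equation}

Chatterjee \cite{chatterjee} proved that $\hat\beta$ is $\sqrt N$-consistent for $d=1$, provided that $J$ has bounded spectral norm and the free energy is non-trivial. His theorem covers spin glasses at all temperatures. Consistency has since been extended to other rates \cite{bm}, to several parameters \cite{gm,dagan}, and to the pair $(\beta,h)$ in spin glasses \cite{csw}. These results give no limit law, and so they do not provide calibrated tests or confidence intervals.

Limit laws are known for other classes of models. Comets and Jan\v zura \cite{cj} proved a randomly normalized central limit theorem for lattice Markov fields, valid in the presence of phase transitions. Dense regular graphs are treated in \cite{xm}. The closest result that we know is due to Deb \cite{deb}, who obtains pivotal limit theorems for a large class of sparse and dense models. For the model (\ref{model}), all these works require $\max_i\sum_j|J_{ij}|$ to stay bounded. In the SK model this quantity is of order $\sqrt N$. To our knowledge the limit law of the MPLE has remained open under Chatterjee's assumptions, and in particular for the SK model at low temperature.

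The present paper determines this law. We exhibit a matrix $\hat\Sigma$, computable from $(J,\sigma)$ in $O(N^2)$ operations once $\hat\theta$ is known, such that
\[
\sqrt N(\hat\theta-\theta_\star)\ \mbox{ is asymptotically }\ \mathbf N(0,\hat\Sigma)
\]
(Theorem \ref{thm:general}). For $d=1$ this holds under the assumptions of \cite{chatterjee} and no others. When $J$ has few triangles we show that $\hat\Sigma_{11}$ stays away from zero at every temperature, and that the studentized estimator of $\beta$ is normal up to an error
\[
O\big(N^{-1/2}\big)
\]
(Theorem \ref{thm:tri}). In the Gaussian SK model the same is true jointly for $(\beta,h)$ (Theorem \ref{thm:sk}).

Our starting point is the analysis of quasi-posterior distributions by Atchad\'e \cite{atchade}. There, a concave quasi-log-likelihood is controlled on a good event, on which the score is small and the Bregman divergence lies below a rate function. Contraction on that event is a deterministic matter, and the model enters only through the probability of the event. In \cite{atchade} that probability is bounded using independent observations. We apply the same scheme to one strongly dependent configuration. It reduces the problem to three facts: a lower bound on the curvature, a limit law for the score, and a lower bound on the variance of the score.

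All three follow from a discrete integration by parts formula, which is a form of the exchangeable pair identity used in \cite{chatterjee}. The use of a random normalization comes from \cite{cj} (see also \cite{deb}), and combining integration by parts with Stein's method is standard (\cite{np}). The new ingredients are a spectral norm bound on the discrete Hessian of the score, and lower bounds localized by slowly varying cutoffs. Because of these we never need $\hat\Sigma$ to concentrate, and we use no information on the structure of the Gibbs measure.

Some questions are not addressed here. We do not study efficiency relative to maximum likelihood, or matrices with unbounded spectral norm. For a general $J$ we also do not rule out that the limiting covariance is singular at exceptional parameter values; in that case our intervals are valid but conservative.

Section \ref{sec:general} contains the general result. Sections \ref{sec:tri} and \ref{sec:sk} treat models with few triangles and the SK model. All proofs are in Section \ref{sec:proofs}.

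\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm on $\R^d$, and $\|\cdot\|$ for the Euclidean norm on $\R^N$ and for the spectral norm. The Frobenius norm is $\fro{\cdot}$, the entrywise product is $\circ$, and $\one=(1,\dots,1)'$. For $\phi:\R\to\R$, $\phi(g)$ is the vector $(\phi(g_k))_k$.

Let $\sigma^i$ be $\sigma$ with its $i$-th spin flipped. For a function $f$ on $\{-1,1\}^N$, we set
\[
\partial_if(\sigma)=\frac{\sigma_i}2\big(f(\sigma)-f(\sigma^i)\big),\qquad \nabla f=(\partial_if)_{1\le i\le N}.
\]
The function $\partial_if$ does not depend on $\sigma_i$. For a field $w:\{-1,1\}^N\to\R^N$, $\nabla w$ is the matrix $(\partial_iw_k)_{i,k}$. Finally, for a real random variable $T$, we let $\dbl(T)=\sup|\E\varphi(T)-\E\varphi(\xi)|$, where $\xi\sim\mathbf N(0,1)$ and the supremum is over $1$-Lipschitz functions $\varphi$ bounded by $1$.

\section{Normal approximation of $\hat\theta$ and $\check\Pi_N$}\label{sec:general}

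Fix a constant $K\ge1$. The matrix $J$ and the true parameter $\theta_\star$ may depend on $N$. The prior density $\pi$ is fixed, bounded, continuous and positive.

\begin{assumption}\label{H1}
$\sigma\sim\PP_{\theta_\star}$, with $\|J\|\le K$, $1/K\le\beta_\star\le K$, and $|h_\star|\le K$.
\end{assumption}

\begin{assumption}\label{H2}
Either (a) $\fro{J}^2\ge N/K$, or (b) $d=1$ and $\log(2^{-N}Z_{\theta_\star})\ge N/K$.
\end{assumption}

\begin{remark}
H\ref{H1} and H\ref{H2}-(b) are the conditions of \cite{chatterjee}. H\ref{H2}-(a) does not involve the temperature. It excludes models such as the Curie--Weiss model, in which $\beta$ and $h$ cannot be estimated jointly (\cite{gm}). With probability tending to one, it holds for the SK model, and for the Hopfield model with a number of patterns proportional to $N$.
\end{remark}

Set $t_k=\tanh(\theta'x_k)$ and $D_k=1-t_k^2$. The score and the normalized curvature of $\log q_\theta$ are
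\[
S(\theta)=\sum_{k=1}^N(\sigma_k-t_k)x_k,\qquad \sH(\theta)=\frac1N\sum_{k=1}^ND_kx_kx_k'.
\]
The role of the variance of the score is played by
\begin{equation}\label{defV}
\sV(\theta)=\frac1{2N}\sum_{i=1}^ND_i\big[x_i\,(\partial_iS(\theta))'+(\partial_iS(\theta))\,x_i'\big].
\end{equation}
Each $\partial_iS$ is obtained by flipping one spin and recomputing the score. We set
\[
\hat\sH=\sH(\hat\theta),\qquad\hat\sV=\sV(\hat\theta),\qquad \hat\Sigma=\hat\sH^{-1}\hat\sV\hat\sH^{-1}.
\]
A statistic is given an arbitrary value when the maximizer, inverse or square root that defines it does not exist. We denote by $\mathcal I(\theta)$ the Fisher information matrix of the model (\ref{model}).

\begin{theorem}\label{thm:general}
Assume H\ref{H1}-H\ref{H2}, and let $N\to\infty$.
\begin{enumerate}
\item The total variation distance between $\check\Pi_N(\cdot|\sigma)$ and $\mathbf N(\hat\theta,(N\hat\sH)^{-1})$ tends to zero in probability.
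\item The sequence $(\sqrt N(\hat\theta-\theta_\star),\hat\Sigma)$ is tight. Each of its weak limit points is the law of a pair $(\Sigma^{1/2}\xi,\Sigma)$, where $\Sigma$ is a random positive semidefinite matrix, and $\xi\sim\mathbf N(0,I_d)$ is independent of $\Sigma$.
\item If moreover $\tr\mathcal I(\theta_\star)=O(N)$, then $\Sigma$ is almost surely nonsingular, and
\[
\sqrt N\,\hat\Sigma^{-1/2}(\hat\theta-\theta_\star)\Rightarrow\mathbf N(0,I_d).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
See Section \ref{sec:pf:general}.
\end{proof}

Part (2) gives valid intervals under H\ref{H1}-H\ref{H2} alone. For any fixed $\eta>0$, the interval
\[
\hat\beta\pm z\sqrt{\max(\hat\Sigma_{11},\eta)/N},
\]
where $z>0$ is a normal quantile, has asymptotic coverage at least equal to its nominal level.

The extra condition in Part (3) holds for most parameter values. Indeed, $\mathcal I$ is the Hessian of $\log Z_\theta$, whose gradient is $O(N)$. Hence $\tr\mathcal I$ has integral $O(N)$ over the parameter box in H\ref{H1}, and the set where $\tr\mathcal I>AN$ has Lebesgue measure $O(1/A)$. Under H\ref{H2}-(a), the studentized limit therefore holds outside a set of parameters whose measure tends to zero. The next two sections remove this exceptional set for the main examples.

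\begin{remark}
The distribution $\check\Pi_N$ has the wrong spread in general. For instance, $\sV(0)=2\sH(0)$ when $d=1$. This can be corrected in the usual way (see \cite{ch,miller} for the general theory, and \cite{rcd} for such adjustments). By Part (1), when $\Sigma$ is nonsingular, the image of $\check\Pi_N$ under
\[
\theta\mapsto\hat\theta+\hat\Sigma^{1/2}\hat\sH^{1/2}(\theta-\hat\theta)
\]
is close in total variation to $\mathbf N(\hat\theta,\hat\Sigma/N)$. By Part (2), its equal-tailed credible intervals and its credible ellipsoids then have asymptotically exact frequentist coverage.
\end{remark}

\section{Models with few triangles}\label{sec:tri}

Our first application concerns the inverse temperature, with the field either absent or unknown. We measure the weight of triangles in $J$ by
\[
\tau(J)=\min\Big\{\frac1N\sum_{i,j,k}|J_{ij}J_{jk}J_{ki}|,\ \ \|J\circ J^2\|+\max_{i,j}|J_{ij}|\Big\}.
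\]
The first term is suited to sparse or bipartite models. The second is suited to dense models, in which the triangles cancel because of their signs.

\begin{theorem}\label{thm:tri}
Assume H\ref{H1} and H\ref{H2}-(a), with $d\in\{1,2\}$. There exist $\tau_0>0$ and $C<\infty$, depending only on $K$, such that if $\tau(J)\le\tau_0$, then
\begin{equation}\label{rate}
\dbl\left(\frac{\sqrt N(\hat\beta-\beta_\star)}{\hat\Sigma_{11}^{1/2}}\right)\le\frac C{\sqrt N}.
\end{equation}
\end{theorem}
\begin{proof}
See Section \ref{sec:pf:tri}.
\end{proof}

We have $\tau(J)=0$ whenever the interaction graph is bipartite. The theorem therefore covers the bipartite SK model, and the Edwards--Anderson model with bounded couplings on boxes of $\mathbb Z^m$. The bound is uniform over the parameter box, critical points included.

\section{The Sherrington--Kirkpatrick model}\label{sec:sk}

Let $J_{ij}=J_{ji}=G_{ij}/\sqrt N$ for $i<j$, where the $G_{ij}$ are i.i.d.\ with mean zero, variance one and a finite fourth moment. The laws below are conditional on $J$.

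\begin{theorem}\label{thm:sk}
Fix $\beta_\star>0$ and $h_\star\in\R$, with $h_\star=0$ if $d=1$. There is a constant $C$, depending only on $\theta_\star$, such that the following statements hold with probability tending to one over $J$.
\begin{enumerate}
\item H\ref{H1}, H\ref{H2}-(a) and the bound (\ref{rate}) hold.
\item If the $G_{ij}$ are Gaussian and $d=2$, then
\[
\sup_{|\ell|=1}\dbl\Big(\sqrt N\,\ell'\hat\Sigma^{-1/2}(\hat\theta-\theta_\star)\Big)\le\frac C{\sqrt N}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
See Section \ref{sec:pf:sk}.
\end{proof}

By the Cram\'er--Wold device, Part (2) implies that $N(\hat\theta-\theta_\star)'\hat\Sigma^{-1}(\hat\theta-\theta_\star)$ is asymptotically $\chi^2_2$. This holds on the whole phase diagram, whether or not replica symmetry is broken.

\section{Proofs}\label{sec:proofs}

Unless $\theta$ is displayed, all quantities are evaluated at $\theta_\star$, and we write $\beta,h,\PP$ for $\beta_\star,h_\star,\PP_{\theta_\star}$. We set $\epsilon=\sigma-t$ and $W=S/\sqrt N$. For a unit vector $u\in\R^d$ we set $S_u=u'S$, with the convention $u_2=0$ if $d=1$.

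The constants $C,c>0$, and those in $O(\cdot)$, may change from line to line. They depend only on $K$ and on the constants in the hypotheses at hand. We may assume that $N$ is large.

By H\ref{H1}, $\sum_kJ_{ik}^2\le K^2$ for all $i$, and $\|g\|\le K\sqrt N$. Hence, for $L>0$,
\begin{equation}\label{frozen}
A_L=\{k:|g_k|>L\}\ \mbox{ has at most } K^2N/L^2 \mbox{ elements, and }\ D_k\ge c_L>0\ \mbox{ for } k\notin A_L.
\end{equation}
Under H\ref{H2}-(a), with $L_0=2K^{5/2}$, it follows that
\begin{equation}\label{mass}
\sum_{i,j\notin A_{L_0}}J_{ij}^2\ge\frac NK-2K^2|A_{L_0}|\ge\frac N{2K}.
\end{equation}
We will constantly use the product rule
\begin{equation}\label{prod}
\partial_i(fF)=f\,\partial_iF+F(\sigma^i)\,\partial_if,\qquad F(\sigma^i)=F-2\sigma_i\partial_iF,
\end{equation}
and the integration by parts formula
\begin{equation}\label{ibp}
\E[\epsilon_if]=\E[D_i\,\partial_if].
\end{equation}
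To see (\ref{ibp}), note that $f-\sigma_i\partial_if$, $\partial_if$ and $t_i$ do not depend on $\sigma_i$, and that $\sigma_i$ has mean $t_i$ and variance $D_i$ given the other spins.

\subsection{Proof of Theorem \ref{thm:general}}\label{sec:pf:general}

We first bound the discrete derivatives of the score. We then draw the consequences of (\ref{ibp}), and construct the good event. The theorem is proved last.

\subsubsection{On the discrete derivatives of the score}

We call a function $\chi$ \emph{slow} if $|\chi|\le C$ and $\|\nabla\chi\|\le C/\sqrt N$ for all $\sigma$. Lipschitz functions and products of slow functions are slow. We call a field $w$ \emph{regular} if $\|w\|\le C\sqrt N$ and $\|\nabla w\|\le C$ for all $\sigma$.

\begin{lemma}\label{lem:der}
Assume H\ref{H1}. The following hold uniformly over $|\theta-\theta_\star|\le1/(2K)$ and unit vectors $u$.
\begin{enumerate}
\item[(a)] If $|\phi(0)|+\|\phi'\|_\infty+\|\phi''\|_\infty\le C$, then $\phi(g)$ is regular. In particular $\epsilon$ is regular.
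\item[(b)] If $w$ and $\tilde w$ are regular, then $\ip{w}{\tilde w}/N$ is slow.
\item[(c)] The field $\nabla S_u$ is regular.
\item[(d)] The entries of $\sH$ and $\sV$ are slow. They are $C$-Lipschitz in $\theta$ for every $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have
\begin{equation}\label{first}
\partial_i\phi(g_k)=J_{ik}\int_0^1\phi'(g_k-2s\sigma_iJ_{ik})\,\mathrm ds .
\end{equation}
So $\nabla\phi(g)=J\diag(\phi'(g))+R$, with $|R_{ik}|\le\|\phi''\|_\infty J_{ik}^2$. The row and column sums of $J\circ J$ are at most $K^2$. Hence $\|R\|\le\|\phi''\|_\infty K^2$ by the Schur test. The bound $\|\phi(g)\|\le C\sqrt N$ is clear.

(b) By (\ref{prod}),
\[
\partial_i\ip w{\tilde w}=[(\nabla\tilde w)w]_i+[(\nabla w)\tilde w]_i-2\sigma_i\sum_k\partial_iw_k\,\partial_i\tilde w_k.
\]
The first two vectors have norm $O(\sqrt N)$, and the entries of the third are $O(1)$.

(c) Set $\psi(z)=(u_1z+u_2)\tanh(\beta z+h)$. Then $S_u=u_1\ip\sigma{J\sigma}+u_2\ip\sigma\one-\sum_k\psi(g_k)$, so
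\begin{equation}\label{grad}
\nabla S_u=2u_1g+u_2\one-(\nabla\psi(g))\one .
\end{equation}
This has norm $O(\sqrt N)$ by (a). Since $\beta\ge1/(2K)$, $\psi''$ is a Schwartz function with seminorms bounded in terms of $K$. Therefore $\psi''(z)=\int e^{\ii\omega z}\nu(\omega)\,\mathrm d\omega$, with $\int(1+\omega^2)|\nu(\omega)|\,\mathrm d\omega\le C$. For $i\ne j$, two applications of (\ref{first}) give
\[
\partial_j\partial_i\psi(g_k)=J_{ik}J_{jk}\int_0^1\!\!\int_0^1\psi''(g_k-2s\sigma_iJ_{ik}-2s'\sigma_jJ_{jk})\,\mathrm ds\,\mathrm ds'.
\]
The Fourier representation separates $i$ from $j$. Define
\[
B_{ik}(\omega)=J_{ik}\int_0^1e^{-2\ii s\omega\sigma_iJ_{ik}}\,\mathrm ds,\qquad\Lambda(\omega)=\diag(e^{\ii\omega g_k}).
\]
Then
\begin{equation}\label{hess}
\partial_j\partial_iS_u=2u_1J_{ij}-\Gamma_{ij}\quad(i\neq j),\qquad\Gamma=\int B(\omega)\Lambda(\omega)B(\omega)'\,\nu(\omega)\,\mathrm d\omega ,
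\end{equation}
while $\partial_i\partial_iS_u=0$. We have $|B_{ik}-J_{ik}|\le|\omega|J_{ik}^2$, so $\|B\|\le K+|\omega|K^2$ and $\|\Gamma\|\le C$. Removing the diagonal of $\Gamma$ at most doubles its norm. This proves (c).

(d) Let $y(z)=(u_1z+u_2)\sech^2(\beta z+h)$ and $\phi(z)=(u_1z+u_2)y(z)$. Then
\[
u'\sH u=\ip{\phi(g)}\one/N,\qquad u'\sV u=\ip{y(g)}{\nabla S_u}/N.
\]
These are slow by (a)--(c), and so are the entries, by polarization. The derivatives of $\phi$, $y$ and $\psi$ with respect to $\theta$ are Schwartz functions with bounded seminorms. By (a) and (\ref{grad}), the derivatives of $u'\sH u$ and $u'\sV u$ in $\theta$ are thus $O(1)$.
\end{proof}

\subsubsection{On integration by parts}

\begin{lemma}\label{lem:ibp}
Assume H\ref{H1}, and let $\chi$ be slow.
\begin{enumerate}
\item[(a)] Let $a$ be a regular field with $\partial_ia_i=0$ for all $i$. Then $\E\ip\epsilon a^2\le CN$; in particular $\E|W|^2\le C$. If $\|\nabla F\|\le C\sqrt N$ and $\E|F|\le C\sqrt N$, then
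\[
\E\big[\chi F\ip\epsilon a\big]=\E\Big[\chi\sum_iD_ia_i\,\partial_iF\Big]+O(\sqrt N).
\]
\item[(b)] Let $\chi\ge0$ and $b>0$. Let $w$ be a field such that, for all $\sigma$, $\|w\|+\fro{\nabla w}\le C\sqrt N$ and $\sum_{i,j}D_jJ_{ij}\partial_jw_i\ge bN$. Then
\[
\E\big[\chi\|w\|^2\big]\ge\frac{b^2}{4K^2}N\,\E\chi-O(1).
\]
\item[(c)] Let $\gamma$ be an $\R^d$-valued function with slow entries, and set $T=\gamma'W$. Let $f:\R\to\mathbb C$ be such that $f$, $f'$ and the Lipschitz constant of $f'$ are bounded by $C$. Then
\[
\E[\chi\,Tf(T)]=\E[\chi\,(\gamma'\sV\gamma)\,f'(T)]+O(N^{-1/2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (\ref{ibp}) and Lemma \ref{lem:der}-(b), $\E\ip\epsilon a^2=\E\sum_iD_ia_i\partial_i\ip\epsilon a\le CN$. This applies to $S_u=\ip\epsilon{u_1g+u_2\one}$. In the second claim, (\ref{ibp}) and (\ref{prod}) show that the error term is
\[
\E\sum_iD_ia_i(F-2\sigma_i\partial_iF)\partial_i\chi.
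\]
Its absolute value is at most $\E[\|a\|\,\|\nabla\chi\|(|F|+2\|\nabla F\|)]=O(\sqrt N)$.

(b) By (\ref{ibp}) and (\ref{prod}),
\[
\E[\chi\ip\epsilon{Jw}]=\E\Big[\chi\sum_{i,j}D_jJ_{ij}\partial_jw_i\Big]+\E\sum_jD_j\,(Jw)_j(\sigma^j)\,\partial_j\chi .
\]
Since $\sum_j(Jw)_j(\sigma^j)^2\le2K^2\|w\|^2+8K^2\fro{\nabla w}^2\le CN$, the last term is $O(1)$. The left side is therefore at least $bN\,\E\chi-O(1)$. We conclude by using
\[
\ip\epsilon{Jw}\le2K\sqrt N\|w\|\le\frac{bN}2+\frac{2K^2}b\|w\|^2.
\]

(c) By Lemma \ref{lem:der}, $\sum_i|\partial_iW|^2\le C$ and $|W|\le C\sqrt N$. By (\ref{prod}), $\partial_iT=\gamma'\partial_iW+r_i$, with $r_i=W(\sigma^i)'\partial_i\gamma$. Hence
\[
\|r\|\le C(1+|W|)/\sqrt N,\qquad\|\nabla T\|\le C.
\]
Since $x_i$ does not depend on $\sigma_i$, (\ref{ibp}) and (\ref{prod}) give
\[
\E[\chi Tf(T)]=\frac1{\sqrt N}\sum_i\E\Big[D_ix_i'\Big(\chi\gamma\,\partial_if(T)+f(T(\sigma^i))\,\partial_i(\chi\gamma)\Big)\Big].
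\]
We have $|D_ix_i|\le C$, because $z\mapsto z\sech^2(\beta z+h)$ is bounded. Also $\sum_i|\partial_i(\chi\gamma)|\le C$, by the Cauchy--Schwarz inequality. So the second term contributes $O(N^{-1/2})$. By Taylor's formula,
\[
\partial_if(T)=f'(T)\,\gamma'\partial_iW+O\big(|r_i|+|\partial_iT|^2\big).
\]
The remainders contribute at most $CN^{-1/2}\E[\sqrt N\|r\|+\|\nabla T\|^2]=O(N^{-1/2})$. The main term is as stated, since $N^{-1/2}\sum_iD_i(\gamma'x_i)(\gamma'\partial_iW)=\gamma'\sV\gamma$ by (\ref{defV}).
\end{proof}

In what follows, $\chi_0$ is a fixed Lipschitz function with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsubsection{On the good event}

\begin{lemma}\label{lem:curv}
Assume H\ref{H1}-H\ref{H2}. There exists $c_0>0$, depending only on $K$, such that
\[
\PP(\lambda_{\min}(\sH)<c_0)\le C/N.
\]
\end{lemma}

\begin{proof}
Assume first H\ref{H2}-(a). Let $\bar t=N^{-1}\sum_kt_k$ and $w=t-\bar t\,\one$. By Lemma \ref{lem:der}, $\bar t$ and $U=\|w\|^2/N$ are slow, and $\fro{\nabla w}\le C\sqrt N$.

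By (\ref{first}), $J_{ij}\partial_jt_i\ge0$ for all $i,j$, and $J_{ij}\partial_jt_i\ge cJ_{ij}^2$ for $i\notin A_{L_0}$. Moreover $|\sum_{i,j}D_jJ_{ij}\partial_j\bar t\,|\le\|J\one\|\,\|\nabla\bar t\|\le C$. With (\ref{frozen}) and (\ref{mass}), this gives $\sum_{i,j}D_jJ_{ij}\partial_jw_i\ge bN$, for some $b>0$ that depends only on $K$.

Take $\eta=b^2/(16K^2)$ and $\chi=\chi_0(U/\eta)$. Lemma \ref{lem:ibp}-(b) gives $2\eta N\,\E\chi\ge4\eta N\,\E\chi-O(1)$. Hence $\PP(U\le\eta)\le\E\chi\le C/N$.

Suppose now that $U>\eta$. Then $\sum_k(t_k-\tanh(\beta z+h))^2\ge\eta N$ for every $z\in\R$. Choose $L\ge2K$ with $4K^2/L^2\le\eta/2$. The indices in $A_L$ contribute at most $\eta N/2$ to this sum. Therefore
\[
\min_{z\in\R}\sum_{k\notin A_L}(g_k-z)^2\ge\frac{\eta N}{2K^2}.
\]
So the matrix $N^{-1}\sum_{k\notin A_L}x_kx_k'$ has determinant at least $c$ and trace at most $C$. By (\ref{frozen}), $\lambda_{\min}(\sH)\ge c$.

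Under H\ref{H2}-(b), we have
\[
\PP\big(\beta\ip\sigma g\le N/K\big)\le2^Ne^{N/(2K)}/Z_{\theta_\star}\le e^{-N/(2K)}.
\]
Outside this event, $\sum_k|g_k|\ge N/K^2$. Since $\sum_{k\in A_L}|g_k|\le K^2N/L$, the choice $L=2K^4$ gives $\sum_{k\notin A_L}|g_k|\ge N/(2K^2)$. Thus $\sum_{k\notin A_L}g_k^2\ge N/(4K^4)$, and $\sH\ge c$.
\end{proof}

By Lemma \ref{lem:der}-(d), there exists $r\in(0,1/(2K)]$, depending only on $K$, such that $\lambda_{\min}(\sH)\ge c_0$ implies $\lambda_{\min}(\sH(\theta))\ge c_0/2$ for $|\theta-\theta_\star|\le r$. Following \cite{atchade}, we introduce a good event and the Bregman divergence:
\[
\mathcal E=\{\lambda_{\min}(\sH)\ge c_0,\ |S|\le c_0rN/8\},\qquad
\mathcal L_\theta=\log q_\theta-\log q_{\theta_\star}-S'(\theta-\theta_\star).
\]

\begin{lemma}\label{lem:good}
Assume H\ref{H1}-H\ref{H2}. Then $\PP(\mathcal E^c)\le C/N$. On $\mathcal E$ we have
\begin{equation}\label{breg}
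\mathcal L_\theta\le-\frac{c_0N}4\,|\theta-\theta_\star|\min(|\theta-\theta_\star|,r),\qquad\theta\in\R^d.
\end{equation}
Furthermore, on $\mathcal E$, $\hat\theta$ exists, is unique, and satisfies
\begin{equation}\label{lin}
\big|\sqrt N(\hat\theta-\theta_\star)-\sH^{-1}W\big|\le\frac{C|W|^2}{\sqrt N},\qquad\|\hat\sH-\sH\|+\|\hat\sV-\sV\|\le\frac{C|W|}{\sqrt N}.
\end{equation}
\end{lemma}

\begin{proof}
The probability bound follows from Lemma \ref{lem:curv} and from $\E|W|^2\le C$. Taylor's formula gives (\ref{breg}) for $|\theta-\theta_\star|\le r$. The bound extends along rays, because $\mathcal L$ is concave and vanishes at $\theta_\star$.

By (\ref{breg}), $q_\theta<q_{\theta_\star}$ whenever $|\theta-\theta_\star|>4|S|/(c_0N)$, and this radius is at most $r/2$. So the maximum is attained in the ball of that radius, where $\log q_\theta$ is strictly concave. In particular $|\hat\theta-\theta_\star|\le C|W|/\sqrt N$. By Lemma \ref{lem:der}-(d),
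\[
0=S(\hat\theta)=S-N\sH(\hat\theta-\theta_\star)+O(N|\hat\theta-\theta_\star|^2).
\]
This gives the first bound in (\ref{lin}). The second is Lemma \ref{lem:der}-(d) again.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:general}-Part(1)}

Fix $A>0$, and work on $\mathcal E\cap\{|W|\le A\}$. In the variable $z=\sqrt N(\theta-\theta_\star)$, the density of $\check\Pi_N$ is proportional to
\[
p_N(z)=\exp(W'z+\mathcal L_\theta)\,\pi(\theta)/\pi(\theta_\star).
\]
By (\ref{breg}), for large $N$, $p_N(z)$ is bounded by a constant multiple of $\exp(A|z|-|z|\min(c_0|z|/4,2A))$, which is integrable. By Lemma \ref{lem:der}-(d) and the continuity of $\pi$, the difference $p_N(z)-\exp(W'z-z'\sH z/2)$ tends to zero uniformly on compact sets. It therefore tends to zero in $L^1$, uniformly over the event. The integral of the Gaussian function is bounded below, so the same holds after normalization.

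The law of $z$ is thus within $o(1)$ of $\mathbf N(\sH^{-1}W,\sH^{-1})$ in total variation. By (\ref{lin}), it is within $o(1)$ of $\mathbf N(\sqrt N(\hat\theta-\theta_\star),\hat\sH^{-1})$. Since $\PP(|W|>A)\le C/A^2$, it remains to let $A\to\infty$. \qed

\subsubsection{Proof of Theorem \ref{thm:general}-Part(2)}

The triple $(W,\sH,\sV)$ is tight. Consider a subsequence along which it converges in law to $(W_\infty,\sH_\infty,\sV_\infty)$. By Lemma \ref{lem:curv}, $\lambda_{\min}(\sH_\infty)\ge c_0$ almost surely.

Fix $\lambda\in\R^d$ and a bounded Lipschitz function $\chi$ of $(\sH,\sV)$. For $s\in[0,1]$, set
\[
\chi_s=\chi\,e^{(s^2-1)\lambda'\sV\lambda/2},\qquad\Psi(s)=\E\big[\chi_s\,e^{\ii s\lambda'W}\big].
\]
Each $\chi_s$ is slow. Lemma \ref{lem:ibp}-(c), with $\gamma=\lambda$ and $f(z)=e^{\ii sz}$, gives
\[
\Psi'(s)=\E\big[\chi_s\,(s\lambda'\sV\lambda+\ii\lambda'W)\,e^{\ii s\lambda'W}\big]=O(N^{-1/2}),
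\]
uniformly in $s$. Hence $\E[\chi e^{\ii\lambda'W}]-\E[\chi e^{-\lambda'\sV\lambda/2}]=\Psi(1)-\Psi(0)\to0$. It follows that, almost surely, for all rational $\lambda$,
\[
\E\big[e^{\ii\lambda'W_\infty}\,\big|\,\sH_\infty,\sV_\infty\big]=e^{-\lambda'\sV_\infty\lambda/2}.
\]
The left side has modulus at most one, so $\sV_\infty$ is positive semidefinite. The conditional law of $W_\infty$ is then $\mathbf N(0,\sV_\infty)$. By Lemma \ref{lem:good}, the pair $(\sqrt N(\hat\theta-\theta_\star),\hat\Sigma)$ converges along the subsequence to $(\sH_\infty^{-1}W_\infty,\Sigma)$, with $\Sigma=\sH_\infty^{-1}\sV_\infty\sH_\infty^{-1}$. Every subsequence has a further subsequence of this kind, which proves the claim. \qed

\subsubsection{Proof of Theorem \ref{thm:general}-Part(3)}

This is a local form of the Cram\'er--Rao inequality. Let $M$ be the sufficient statistic of (\ref{model}), so that $\partial_iM=x_i$. Set $Y=(M-\E M)/\sqrt N$. By assumption, $\E|Y|^2=\tr\mathcal I(\theta_\star)/N\le A$ for some constant $A$.

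Let $\gamma$ be a Lipschitz function of $(\sH,\sV)$ with values in the unit ball of $\R^d$. Applying Lemma \ref{lem:ibp}-(a) entrywise, we get
\[
\E[(\gamma'W)(\gamma'Y)]=\E[\gamma'\sH\gamma]+o(1),\qquad\E[(\gamma'W)^2]=\E[\gamma'\sV\gamma]+o(1).
\]
By the Cauchy--Schwarz inequality, along the subsequence of Part (2),
\[
\big(\E[\gamma'\sH_\infty\gamma]\big)^2\le A\,\E[\gamma'\sV_\infty\gamma],\qquad\gamma=\gamma(\sH_\infty,\sV_\infty).
\]
By approximation in $L^2$, this extends to all measurable $\gamma$ with values in the unit ball. Take for $\gamma$ a unit vector in the kernel of $\sV_\infty$ when $\sV_\infty$ is singular, and $\gamma=0$ otherwise. The right side vanishes, and $\lambda_{\min}(\sH_\infty)\ge c_0$. So $\sV_\infty$, and hence $\Sigma$, is almost surely nonsingular. The continuous mapping theorem ends the proof. \qed

\subsection{Proof of Theorem \ref{thm:tri}}\label{sec:pf:tri}

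We show that the variance of the score is large when its gradient is large, and that the gradient is large when $J$ has few triangles.

\begin{lemma}\label{lem:var}
Assume H\ref{H1}. Let $u$ be a unit vector and $b>0$. Suppose that, for every slow $\chi\ge0$,
\begin{equation}\label{dirichlet}
\E\Big[\chi\sum_iD_i(\partial_iS_u)^2\Big]\ge bN\,\E\chi-O(1).
\end{equation}
Then there exists $\eta>0$, depending only on $K$ and $b$, such that $\PP(u'\sV u\le\eta)=O(N^{-1/2})$.
\end{lemma}

\begin{proof}
Let $R=\ip\epsilon{\nabla S_u}$. The field $\nabla S_u$ is regular, and its $i$-th entry does not depend on $\sigma_i$. By Lemmas \ref{lem:der} and \ref{lem:ibp}-(a), both $S_u$ and $R$ have gradient of norm $O(\sqrt N)$ and second moment $O(N)$. Take $\chi=\chi_0(u'\sV u/\eta)$. Three applications of Lemma \ref{lem:ibp}-(a) give
\begin{align*}
\E[\chi S_uR]&\ge bN\,\E\chi-O(\sqrt N),\\
\E[\chi S_u^2]&\le2\eta N\,\E\chi+O(\sqrt N),\\
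\E[\chi R^2]&\le C_1N\,\E\chi+O(\sqrt N).
\end{align*}
Here $C_1$ depends only on $K$; only the $O(\cdot)$ terms depend on $\eta$. We use $S_uR\le\lambda S_u^2/2+R^2/(2\lambda)$ with $\lambda=2C_1/b$, and choose $\eta=b/(4\lambda)$. This yields $(b/2)N\,\E\chi\le O(\sqrt N)$.
\end{proof}

\begin{lemma}\label{lem:tri}
Assume H\ref{H1} and H\ref{H2}-(a), and let $\alpha\in(0,1]$. There exist positive $\tau_0,\eta,C$, depending only on $K$ and $\alpha$, such that if $\tau(J)\le\tau_0$, then
\[
\PP\big(u'\sV u\le\eta\ \mbox{ for some unit vector } u\mbox{ with }|u_1|\ge\alpha\big)\le C/\sqrt N.
\]
\end{lemma}

\begin{proof}
Fix a unit vector $u$ with $u_1\ge\alpha$; the case $u_1\le-\alpha$ follows by changing $u$ to $-u$. By (\ref{hess}), and since $J_{ii}=0$,
\[
\sum_{i,j}D_jJ_{ij}\,\partial_j\partial_iS_u=2u_1\sum_{i,j}D_jJ_{ij}^2-\tr(\diag(D)J\Gamma).
\]
The first sum on the right is at least $cN$, by (\ref{frozen}) and (\ref{mass}).

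We claim that $|\tr(\diag(D)J\Gamma)|\le C\tau(J)N$. Since $|B_{ik}|\le|J_{ik}|$, the trace is at most $C\sum_{i,j,k}|J_{ij}J_{jk}J_{ki}|$ in absolute value. For the other bound, set $J_{\max}=\max_{i,j}|J_{ij}|$. We have $\fro{B-J}\le|\omega|KJ_{\max}\sqrt N$. So replacing both factors $B$ by $J$ in $\tr(\diag(D)JB\Lambda B')$ changes it by at most $C(1+\omega^2)J_{\max}N$. What remains is
\[
\tr(\diag(D)J^2\Lambda J)=\sum_{j,k}D_j(J\circ J^2)_{jk}\,e^{\ii\omega g_k},
\]
which has modulus at most $N\|J\circ J^2\|$. Integrating against $\nu$ proves the claim.

Next we remove the sites with large local fields. Let $L\ge K$. Let $\rho:\R\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $\{|z|\le L+2K\}$ and to $0$ on $\{|z|\ge L+2K+1\}$. Set $w_i=\rho(g_i)\,\partial_iS_u$. By (\ref{prod}),
\[
|\partial_jw_i|\le|\partial_j\partial_iS_u|+|J_{ij}|\,|\partial_iS_u|,
\]
so $\|w\|+\fro{\nabla w}\le C\sqrt N$. A flip changes $g_i$ by at most $2K$. Hence $\partial_jw_i=\partial_j\partial_iS_u$ for all $j$ when $i\notin A_L$. The other indices contribute
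\[
\sum_{i\in A_L}\sum_j|J_{ij}|\big(|\partial_jw_i|+|\partial_j\partial_iS_u|\big)\le C\sum_{i\in A_L}(1+|\partial_iS_u|)\le\frac{CN}L,
\]
by (\ref{frozen}) and the Cauchy--Schwarz inequality, with $C$ independent of $L$. Altogether, for every $\sigma$,
\[
\sum_{i,j}D_jJ_{ij}\partial_jw_i\ge\big(2c\alpha-C\tau(J)-C/L\big)N\ge c\alpha N,
\]
once $\tau_0$ is small and $L$ is large in terms of $K$ and $\alpha$.

By (\ref{frozen}), $\|w\|^2\le C_L\sum_iD_i(\partial_iS_u)^2$. Lemma \ref{lem:ibp}-(b) thus gives (\ref{dirichlet}), with $b$ depending only on $K$ and $\alpha$. Lemma \ref{lem:var} then gives the bound for the fixed vector $u$. Since $u\mapsto u'\sV u$ is $C$-Lipschitz, a union bound over a net of bounded size finishes the proof, after halving $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tri}]
Write $\bar\Sigma=\sH^{-1}\sV\sH^{-1}$, and let $e_1$ be the first coordinate vector. If $\lambda_{\min}(\sH)\ge c_0$, the vector $u=\sH^{-1}e_1$ satisfies $u_1\ge1/\|\sH\|\ge c$ and $|u|\le1/c_0$. Also $\bar\Sigma_{11}=u'\sV u$. We apply Lemma \ref{lem:tri} with $\alpha$ depending only on $K$. Together with Lemma \ref{lem:curv}, it shows that for some $\eta'>0$ the event
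\[
\mathcal G=\{\lambda_{\min}(\sH)\ge c_0,\ \bar\Sigma_{11}\ge\eta'\}
\]
has probability at least $1-C/\sqrt N$.

The map $(\sH,\sV)\mapsto\sH^{-1}e_1/\bar\Sigma_{11}^{1/2}$ is bounded and Lipschitz on the set of pairs that can occur on $\mathcal G$. Let $\gamma$ be a bounded Lipschitz extension of this map, evaluated at $(\sH,\sV)$. Then $\gamma$ is slow, and $\gamma'\sV\gamma=1$ on $\mathcal G$. Set $T=\gamma'W$.

Let $\varphi$ be $1$-Lipschitz, and $\xi\sim\mathbf N(0,1)$. By \cite[Lemma 2.4]{cgs}, Stein's equation $f'(z)-zf(z)=\varphi(z)-\E\varphi(\xi)$ has a solution with $\|f\|_\infty\le2$, $\|f'\|_\infty\le1$ and $\|f''\|_\infty\le2$. Lemma \ref{lem:ibp}-(c) gives
\[
|\E\varphi(T)-\E\varphi(\xi)|\le\E|1-\gamma'\sV\gamma|+\frac C{\sqrt N}\le\frac{C}{\sqrt N}.
\]

Finally, consider the event $\mathcal G\cap\mathcal E\cap\{|W|\le c\sqrt N\}$, with $c$ small. It has probability at least $1-C/\sqrt N$. On this event, (\ref{lin}) shows that $\hat\Sigma_{11}\ge\eta'/2$, and that the statistic in (\ref{rate}) differs from $T$ by at most $C|W|^2/\sqrt N$. Since $\E|W|^2\le C$, the theorem follows.
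\end{proof}

\subsection{Proof of Theorem \ref{thm:sk}}\label{sec:pf:sk}

We use the theorem of Bai and Yin \cite{by}: a symmetric $N\times N$ matrix with zero diagonal, whose entries above the diagonal are i.i.d.\ with mean zero, variance $s^2$ and finite fourth moment, has spectral norm $(2s+o(1))\sqrt N$.

\begin{proof}[Proof of Part(1)]
In probability, $\|J\|\to2$, $\fro J^2/N\to1$ and $\max_{i,j}|J_{ij}|\to0$. So H\ref{H1} and H\ref{H2}-(a) hold with probability tending to one, with $K=\max(3,\beta_\star,1/\beta_\star,|h_\star|)$.

Let $Q=J\circ J^2$. Each term of $\tr Q^4$ is a product of twelve entries of $J$, indexed by the edges of four triangles whose union is connected. Each edge appears at most four times, so the term has expectation $O(N^{-6})$. The expectation vanishes unless each edge appears at least twice, and in that case there are at most six distinct edges. A connected graph with at most six edges, each lying in a triangle, has at most five vertices. Hence $\E\tr Q^4=O(1/N)$. It follows that $\tau(J)\to0$ in probability, and Theorem \ref{thm:tri} applies.
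\end{proof}

\begin{proof}[Proof of Part(2)]
We first verify (\ref{dirichlet}) for $u=e_2=(0,1)'$, by a Gaussian conditioning argument of the kind used in \cite{bolthausen}. Here $\psi(z)=\tanh(\beta z+h)$.

Let $\tilde J$ be $J$ with independent $\mathbf N(0,2/N)$ entries added on the diagonal. This is a GOE matrix. Set $\tilde g=\tilde J\sigma$. With probability tending to one, $\|J\|$ and $\|\tilde J\|$ are at most $3$, and
\[
\max_{i,j}|J_{ij}|+\|\tilde J-J\|+\|J\circ J-N^{-1}\one\one'\|=o(1).
\]
For the last norm, apply \cite{by} to the entries $G_{ij}^2-1$. By (\ref{first}),
\[
\partial_i\psi(g_k)=J_{ik}\psi'(g_k)-\sigma_iJ_{ik}^2\psi''(g_k)+O(|J_{ik}|^3).
\]
With (\ref{grad}), this gives, uniformly in $\sigma$,
\begin{equation}\label{skgrad}
\Big\|\nabla S_{e_2}-\one+\tilde J\psi'(\tilde g)-\Big(\frac1N\sum_k\psi''(g_k)\Big)\sigma\Big\|=o(\sqrt N).
\end{equation}

Fix $\sigma$. Let $I=\{k:|\tilde g_k|\le5\}$. Let $P$ be the orthogonal projection on the space $\mathcal U$ of vectors that are supported in $I$ and orthogonal to $\one$, $\sigma$ and $\tilde g$. Let $v$ be the projection of $\psi'(\tilde g)$ on $\sigma^\perp$. Then $I$, $P$ and $v$ are functions of $\tilde g$, and $P\tilde J\psi'(\tilde g)=P\tilde Jv$.

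By orthogonal invariance, the compression of $\tilde J$ to $\sigma^\perp$ is independent of $\tilde g$, and is a GOE matrix on that space with off-diagonal variance $1/N$. Given $\tilde g$, the vector $P\tilde Jv$ is therefore centered Gaussian on $\mathcal U$, with covariance at least $\|v\|^2/N$ times the identity. If $\|\tilde g\|\le3\sqrt N$, then $\dim\mathcal U\ge16N/25-3\ge N/2$. The small ball bound for chi-square variables gives, for a small absolute constant $\eta_0>0$,
\[
\Pr\big(\|\tilde g\|\le3\sqrt N,\ \|P\tilde Jv\|<\eta_0\|v\|\big)\le(C\eta_0)^{N/2}\le4^{-N},
\]
where $\Pr$ refers to the disorder. We take a union bound over the $2^N$ configurations, and use (\ref{skgrad}) and the fact that $D_k\ge c$ on $I$. With probability tending to one over the disorder, we obtain
\begin{equation}\label{sklow}
\Big(\sum_iD_i(\partial_iS_{e_2})^2\Big)^{1/2}\ge c\,\|P\nabla S_{e_2}\|\ge c\,\eta_0\|v\|-o(\sqrt N)\qquad\mbox{for all }\sigma .
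\end{equation}

Fix such a disorder. By (\ref{frozen}), $\sum_k(1\pm t_k)\ge cN$. By Lemma \ref{lem:ibp}-(a), $\E\ip\epsilon\one^2\le CN$. So, with $\PP$-probability at least $1-C/N$, each sign occurs at least $c_1N$ times in $\sigma$, where $c_1>0$ depends only on $K$. Since $\psi'>0$,
\[
\|v\|^2=\min_{\lambda\in\R}\|\psi'(\tilde g)-\lambda\sigma\|^2\ge\min_{s=\pm1}\sum_{k:\,\sigma_k=s}\psi'(\tilde g_k)^2 .
\]
At most $c_1N/2$ indices satisfy $|\tilde g_k|>(18/c_1)^{1/2}$. Hence $\|v\|^2\ge cN$ on the same event. With (\ref{sklow}), this proves (\ref{dirichlet}) for $u=e_2$, with $b$ depending only on $K$.

By Lemma \ref{lem:var}, $\sV_{22}>\eta$ with $\PP$-probability at least $1-C/\sqrt N$. Since $\|\sV\|\le C$, on this event $u'\sV u\ge\eta/2$ for all unit vectors with $|u_1|\le\alpha$, where $\alpha>0$ depends only on $K$. Lemma \ref{lem:tri} covers the other unit vectors, because $\tau(J)\to0$. Therefore
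\[
\PP(\lambda_{\min}(\sV)<c)\le C/\sqrt N.
\]
We now repeat the proof of Theorem \ref{thm:tri}, with $\mathcal G=\{\lambda_{\min}(\sH)\ge c_0,\ \lambda_{\min}(\sV)\ge c\}$ and with the map $(\sH,\sV)\mapsto\sH^{-1}\bar\Sigma^{-1/2}\ell$. On $\mathcal G$ this map is bounded and Lipschitz, uniformly in $\ell$, and its value $\gamma$ satisfies $\gamma'\sV\gamma=1$. This gives the stated bound.
\end{proof}

\end{document}
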